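# The Ramsey–Turán density of the octahedron is 1/8

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $n$-vertex graphs with $(1/8-o(1))n^2$ edges and independence number $o(n)$ that contain neither $K_4$ nor the octahedron $K_{2,2,2}$. This gives a negative answer to a 1983 question of Erdős, Hajnal, Sós and Szemerédi, and matches their upper bound. As a consequence, we determine the Ramsey–Turán density of every complete multipartite graph.

## 1. Introduction

Let $\mathbf{RT}(n,F,m)$ be the maximum number of edges in an $n$-vertex $F$-free graph with independence number less than $m$. The *Ramsey–Turán density* of $F$ is
$$\theta(F)=\lim_{\varepsilon\to0}\limsup_{n\to\infty}\frac{\mathbf{RT}(n,F,\varepsilon n)}{n^2}.$$
Szemerédi [21] proved that $\theta(K_4)\le1/8$, and Bollobás and Erdős [4] gave a matching construction on the high-dimensional sphere. Work of Erdős and Sós [9] and of Erdős, Hajnal, Sós and Szemerédi [8] settled all cliques:
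$$\theta(K_{2j+1})=\frac12\Big(1-\frac1j\Big),\qquad \theta(K_{2j})=\frac12\Big(1-\frac3{3j-2}\Big).\tag{1}$$
Fox, Loh and Zhao [10] analysed the critical window around $n^2/8$ edges for $K_4$. Lüders and Reiher [15] found the exact dependence on small $\varepsilon$ for every clique.

For a general graph $F$, let $q(F)$ be the least $q\ge3$ such that $V(F)$ can be partitioned into $\lfloor q/2\rfloor$ sets that induce forests and, if $q$ is odd, one further independent set. Erdős, Hajnal, Sós and Szemerédi [8] proved that
$$\theta(F)\le\theta(K_{q(F)}).\tag{2}$$
For the octahedron this gives $0\le\theta(K_{2,2,2})\le1/8$, and they asked whether $\theta(K_{2,2,2})=0$.

The question is repeated by Simonovits and Sós [19], by Sudakov [20], and by Liu, Reiher, Sharifzadeh and Staden [14]. Balogh and Lenz [3] call it the "simplest" major open question about (2). Erdős suggested that a modification of the Bollobás–Erdős graph might give positive density (see [3]). Rödl [18] modified that graph to exclude both $K_4$ and $K_{3,3,3}$. To our knowledge, neither bound on $\theta(K_{2,2,2})$ has been improved since 1983. We determine the value.

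**Theorem 1.** There are $n$-vertex graphs with $(1/8-o(1))n^2$ edges and independence number $o(n)$ that contain neither $K_4$ nor $K_{2,2,2}$. In particular,
$$\theta(K_{2,2,2})=\frac18 .$$

Because both graphs are excluded at once, it follows that (2) is sharp for all complete multipartite graphs. The bipartite ones have density $0$ by (2).

**Theorem 2.** Let $F$ be a complete $r$-partite graph, $r\ge3$, with classes of sizes $n_1\ge\dots\ge n_r$. Then $\theta(F)=\theta(K_q)$, where
$$q=q(F)=\min\Big\{q\ge3:\ \sum_{i>\lceil q/2\rceil}n_i\le\lfloor q/2\rfloor\Big\}.$$

### Outline

As in the Bollobás–Erdős graph, there are two sparse halves $X$ and $Y$, with density almost $1/2$ between them. The neighbourhood in $Y$ of a vertex of $X$ is roughly a Gaussian half-space. The difficulty lies in the common neighbourhood of two adjacent vertices of $X$. It cannot always be empty, since the neighbours in $X$ of a typical vertex of $Y$ must span an edge.

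We confine this common neighbourhood to a bounded region of a graph $H$ of large girth, of which $Y$ is a lift. We orient the edges meeting that region so that their heads are distinct. We then arrange that whenever such an edge lies in one of the two neighbourhoods, its head is missing from the other. This excludes both $K_4$ and $K_{2,2,2}$. There are three main ingredients.

* A localized form of Gaussian concentration. A typical Gaussian vector can be moved into any given large set by a shift that is noticeable only at a fixed, bounded set of vertices.
* Random *walls*, deleted from each neighbourhood, which separate those vertices from the bulk of $H$.
* A coupling of two Gaussian vectors that are almost opposite outside the walls. Inside, a sparse random set deleted from each neighbourhood is correlated with the Gaussian vector of the other.

Several ideas are borrowed. Half-spaces and nearly antipodal edges come from [4], and the use of blow-ups with random sparsification comes from [18]. The mod 2 homology cover and its embedding in a Hamming cube were used by Arzhantseva, Guentner and Špakula [1] and by Ostrovskii [17]. Lemma 4 adapts the hypercontractive method of Friedgut's junta theorem [11]; see [5, 13] for Gaussian versions of that method. Our use of it was inspired by Dinur and Friedgut's work on intersecting families [6].

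## 2. Reduction to compatible sets

Let $H$ be a graph on $V$. Call two sets $A,A'\subseteq V$ *compatible* if

* **(C1)** no edge of $H$ has both ends in $A\cap A'$, and
* **(C2)** $H$ has no path $c\,y\,c'$ on three distinct vertices with $c,c'\in A\cap A'$ and $y\in A\cup A'$.

Sections 3–6 prove the following statement.

**Proposition 3.** For every $0<\varepsilon<1/10$ there are a finite graph $H$ on a set $V$, with no cycle of length 3 or 4, and a random set $\mathbf A\subseteq V$, such that:

* **(a)** every $U\subseteq V$ with $|U|\ge\varepsilon|V|$ spans at least $\varepsilon^{-2}|V|$ edges;
* **(b)** $\mathbb E|\mathbf A|\ge(1/2-\varepsilon)|V|$;
* **(c)** every family $\mathcal S\subseteq2^V$ with $\mathbb P(\mathbf A\in\mathcal S)\ge\varepsilon$ contains two compatible sets, possibly equal.

**Proof of Theorem 1.** Fix $\varepsilon$, $H$ and $\mathbf A$, and let $n\to\infty$. Put $m=\lfloor n/(2|V|)\rfloor$ and $Y=V\times[m]$, and let $X$ be a set of $n-|Y|$ further vertices. Give each $x\in X$ a *type* $A_x\subseteq V$, so that each set $A$ is the type of $\mathbb P(\mathbf A=A)|X|+O(1)$ vertices. Join $x$ to all of $A_x\times[m]$. By (b), this creates at least $(1/2-\varepsilon-o(1))n^2/4$ edges.

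*Edges in $Y$.* For each edge $uv$ of $H$, independently, put a uniformly random perfect matching between the fibres $\{u\}\times[m]$ and $\{v\}\times[m]$. A two-edge path in $Y$ projects to a two-edge path in $H$, so $Y$ has no cycle of length 3 or 4.

A set $S\subseteq Y$ with $|S|\ge2\varepsilon|Y|$ has at least $\varepsilon m$ vertices in each of at least $\varepsilon|V|$ fibres. A random matching between two such fibres has no edge inside $S$ with probability at most $(1-\varepsilon)^{\varepsilon m}\le e^{-\varepsilon^2m}$. By (a), $S$ is independent with probability at most $e^{-|Y|}$. Hence we can choose the matchings so that no such $S$ is independent.

*Edges in $X$.* Let $S\subseteq X$ with $|S|\ge3\varepsilon|X|$. Let $\mathcal S$ consist of the types $A$ of positive probability that occur at least $\varepsilon\,\mathbb P(\mathbf A=A)|X|$ times in $S$. Then $3\varepsilon\le\mathbb P(\mathbf A\in\mathcal S)+\varepsilon+o(1)$. By (c), $S$ contains at least $c_0n^2$ pairs with compatible types, where $c_0>0$ does not depend on $S$ or $n$.

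Join each pair in $X$ with compatible types independently with probability $n^{-9/10}$. By the Chernoff bound and a union bound, with high probability every such $S$ spans at least $c_0n^{11/10}/2$ edges. The expected number of cycles of length 3 or 4 is $O(n^{2/5})$. We can therefore delete an edge from each of these cycles and still leave an edge in every such $S$.

The whole graph has independence number at most $3\varepsilon n$. A copy of $K_4$ would have two vertices in each of $X$ and $Y$, contradicting (C1).

Suppose that there is a copy of $K_{2,2,2}$. Any four of its vertices span a 4-cycle, so it has three vertices in each of $X$ and $Y$. Neither triple is a triangle. Its classes therefore have the form $\{x,x'\}\subseteq X$, $\{c,c'\}\subseteq Y$ and $\{x'',y\}$ with $x''\in X$ and $y\in Y$. The path $c\,y\,c'$ projects to a path of $H$ with ends in $A_x\cap A_{x''}$ and middle vertex in $A_x$. Since $xx''$ is an edge, this contradicts (C2).

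Letting $\varepsilon\to0$ sufficiently slowly gives the required graphs. The upper bound on $\theta(K_{2,2,2})$ is (2). ∎

**Proof of Theorem 2.** For a set of vertices of $F$, the following are equivalent: it induces a forest; it spans no cycle of length 3 or 4; all but at most one of its vertices lie in a single class. This gives the formula for $q(F)$. By (2), it remains to prove the lower bound when $q\ge4$. We use Erdős's graphs [7] with no cycle of length 3 or 4 and with sublinear independence number.

If $q=2j+1$, take the complete join of $j$ such graphs of nearly equal order. It is $F$-free because $F$ has no partition into $j$ induced forests, and it has $(\theta(K_q)-o(1))n^2$ edges.

If $q=2j$, take the complete join of $j-2$ such graphs, each on about $3n/(3j-2)$ vertices, and a graph from Theorem 1 on about $4n/(3j-2)$ vertices. The number of edges is
$$\frac{n^2}2\Big(1-\frac{9(j-2)+12}{(3j-2)^2}+o(1)\Big)=(\theta(K_q)+o(1))n^2 .$$
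An induced subgraph of $F$ with no $K_4$ and no $K_{2,2,2}$ meets at most three classes. If it meets three, it meets one of them in a single vertex. In either case it splits into an induced forest and an independent set. A copy of $F$ in the join would thus split into $j-1$ induced forests and an independent set, contradicting $q(F)=2j$. ∎

## 3. Localized Gaussian concentration

Write $\gamma$ for the standard Gaussian measure on a finite-dimensional Euclidean space. Let
$$P_tf(x)=\mathbb E f\big(e^{-t}x+\sqrt{1-e^{-2t}}\,g\big),\qquad g\sim\gamma,$$
be the Ornstein–Uhlenbeck semigroup. We use the following standard facts; see [2] and [16, Chapter 11].

If $|f|\le1$, then
$$|\nabla P_tf|\le(e^{2t}-1)^{-1/2},\qquad\|\nabla^2P_tf\|_{\rm HS}\le\sqrt2\,(e^{2t}-1)^{-1}.\tag{3}$$
Indeed, these derivatives equal $(e^{2t}-1)^{-1/2}\mathbb E[g f(\cdot)]$ and $(e^{2t}-1)^{-1}\mathbb E[(gg^{\mathsf T}-\mathrm{Id})f(\cdot)]$, and Bessel's inequality applies. We also have $\nabla P_{t+t'}f=e^{-t}P_t\nabla P_{t'}f$. For Lipschitz $\Phi$,
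$$\operatorname{Cov}_\gamma(\Phi,f)=\int_0^\infty\mathbb E\langle\nabla\Phi,\nabla P_tf\rangle\,dt.\tag{4}$$
Finally, let $g,g'$ be $\lambda$-correlated standard Gaussian vectors, with $0<\lambda<1$. For a smooth vector-valued function $v$ and a Borel set $E$,
$$\mathbb E|v(g)-v(g')|^2\le2(1-\lambda)\,\mathbb E\|\nabla v\|_{\rm HS}^2,\qquad\mathbb P(g,g'\in E)\le\gamma(E)^{2/(1+\lambda)}.\tag{5}$$
The first inequality follows from the Hermite expansion and $1-\lambda^j\le j(1-\lambda)$. The second follows from hypercontractivity.

**Lemma 4.** Let $\alpha,\tau\in(0,1)$, and put $C=100/\alpha$ and $\delta=(\alpha\tau/200)^2$. For every $D\ge1$ there is $L=L(\delta,D)\ge1$ with the following property.

Let $(\varphi_y)_{y\in V}$ be a finite family of unit vectors such that
$$\#\{y:|\langle u,\varphi_y\rangle|\ge\delta\}\le D\quad\text{whenever }|u|\le1.\tag{6}$$
For every Borel set $S$ with $\gamma(S)\ge\alpha$, there is $J\subseteq V$ with $|J|\le L$ such that, with probability at least $0.95$, a standard Gaussian vector $g$ admits some $g_*\in S$ with
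$$|g_*-g|<C\qquad\text{and}\qquad|\langle g_*-g,\varphi_y\rangle|<\tau\ \text{ for all }y\notin J.\tag{7}$$

Note that $J$ does not depend on $g$, and $L$ depends neither on $|V|$ nor on the dimension.

**Proof.** Let $f=\mathbf 1_S$ and $v=\sqrt{2\delta}\,\nabla P_\delta f$. By (3), $|v|\le1$ and $\|\nabla v\|_{\rm HS}^2\le1/\delta$. Put
$$E_y=\{x:|\langle v(x),\varphi_y\rangle|\ge\delta\}.$$
By (6), $\sum_y\gamma(E_y)\le D$. Let $\lambda=1-\delta^4/2$, and define $\kappa>0$ by $D\kappa^{(1-\lambda)/(1+\lambda)}=\delta$. Set $J=\{y:\gamma(E_y)>\kappa\}$, so that $|J|\le L:=D/\kappa$. Define the seminorm $|u|_J=\max_{y\notin J}|\langle u,\varphi_y\rangle|$, taken to be $0$ if $J=V$.

Let $g,g'$ be $\lambda$-correlated. If $|v(g)|_J\ge2\delta$, then either $|v(g)-v(g')|>\delta$, or $g,g'\in E_y$ for some $y\notin J$. By (5),
$$\mathbb P\big(|v(g)|_J\ge2\delta\big)\le\frac{2(1-\lambda)}{\delta^3}+\sum_{y\notin J}\gamma(E_y)^{2/(1+\lambda)}\le2\delta.$$
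Hence $\mathbb E|v|_J\le4\delta$, that is, $\mathbb E|\nabla P_\delta f|_J\le2\sqrt{2\delta}$. For $t\ge\delta$, the commutation formula and Jensen's inequality give
$$\mathbb E|\nabla P_tf|_J\le e^{-(t-\delta)}\,2\sqrt{2\delta}.$$
For $t<\delta$, (3) gives the bound $(2t)^{-1/2}$. Therefore
$$\int_0^\infty\mathbb E|\nabla P_tf|_J\,dt\le3\sqrt{2\delta}\le5\sqrt\delta.$$
Also $\int_0^\infty\mathbb E|\nabla P_tf|\,dt\le\pi/2$ by (3).

Consider the norm $\|u\|=|u|/C+|u|_J/\tau$, and let $\Phi(x)=\inf_{x'\in S}\|x-x'\|$. Then $\Phi$ vanishes on $S$, and almost everywhere $|\langle\nabla\Phi,u\rangle|\le\|u\|$ for all $u$. By (4),
$$\alpha\,\mathbb E\Phi\le-\operatorname{Cov}_\gamma(\Phi,f)\le\frac\pi{2C}+\frac{5\sqrt\delta}\tau=\alpha\Big(\frac\pi{200}+\frac1{40}\Big)<0.05\,\alpha.$$
By Markov's inequality, $\Phi(g)<1$ with probability at least $0.95$. This gives (7). ∎

## 4. The graph $H$

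Fix $\varepsilon$ and put $\tau=\varepsilon/10$. Let $h$ be an integer that is large in terms of $\varepsilon$, and set
$$s=2^h,\qquad k=s^4,\qquad\rho=1-1/h.$$
The integer $\Lambda$ will be chosen last, and will be large in terms of all the other constants.

### 4.1. Points and blocks

There are finite bipartite graphs with any two prescribed degrees (each at least 2) and arbitrarily large girth [12]. Take a connected one, $Q_0$, with degree $k$ on one side, degree $s$ on the other, and girth greater than $4\Lambda$. At each vertex of degree $s$, label the incident edges bijectively by $\{\pm1\}^h$. Fix a vertex $p_0$ of degree $k$.

We pass to the mod 2 homology cover $Q$ of $Q_0$. For $z\subseteq E(Q_0)$, let $\partial z$ be the set of vertices of odd degree in $z$. The vertices of $Q$ are the sets $z$ for which $\partial z\,\triangle\,\{p_0\}$ consists of a single vertex, denoted by $\pi(z)$. Join $z$ to $z\triangle\{e\}$ for each edge $e$ incident with $\pi(z)$. Then $\pi$ is a covering map, so $Q$ inherits the degrees and edge labels of $Q_0$ and has girth greater than $4\Lambda$.

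Call the vertices of $Q$ of degree $k$ *points*, and let $V$ be the set of points. Call the vertices of degree $s$ *blocks*. We identify a block with its set of $s$ neighbouring points, which it labels bijectively by $\{\pm1\}^h$.

For points $y,y'$, put
$$d(y,y')=\tfrac12|y\triangle y'|.$$
This is a metric. It is integer-valued, because every vertex of $Q_0$ of degree $s$ has even degree in $y\triangle y'$.

If $0<d(y,y')\le\Lambda$, then $y\triangle y'$ is a forest with at most two vertices of odd degree. It is therefore a path from $\pi(y)$ to $\pi(y')$, and it lifts to a path of length $2d(y,y')$ from $y$ to $y'$. Conversely, a path of length $2j\le2\Lambda$ between two points of $Q$ projects to a path of $Q_0$, so its ends are at $d$-distance $j$. We obtain two consequences.

* **(Q1)** For $0\le r\le\Lambda$, a $d$-ball of radius $r$ contains at most $(ks)^r$ points.
* **(Q2)** The vertices within graph distance $\Lambda$ of any point induce a tree in $Q$. The distance between two points in this tree is twice their $d$-distance.

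From now on, "distance" means $d$. The distance between two sets is the minimum over their elements.

### 4.2. The edges

Let $\Gamma$ be the graph on $\{\pm1\}^h$ in which two vectors are adjacent if they agree in at most $h^{2/3}$ coordinates. Through its labels, each block carries a copy of $\Gamma$.

**Lemma 5.** If $h$ is large, we can choose one edge of $\Gamma$ in each block so that the resulting graph $H$ on $V$ satisfies Proposition 3(a) and has no cycle of length 3 or 4.

**Proof.** Let $S\subseteq\{\pm1\}^h$ have density at least $\varepsilon/2$. By concentration on the cube, the Hamming neighbourhoods of $S$ and $-S$ of radius $h^{2/3}/2$ both have density $1-o(1)$. They intersect, so $S$ spans an edge of $\Gamma$.

Choose the edge in each block of $Q$ uniformly and independently. Let $U\subseteq V$ with $|U|\ge\varepsilon|V|$. Then $U$ has density at least $\varepsilon/2$ in at least an $\varepsilon/2$ fraction of the $k|V|/s$ blocks. Each of these blocks contributes an edge inside $U$ with probability at least $s^{-2}$. Different blocks contribute different edges, because they share at most one point.

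The expected number of edges in $U$ is thus at least $\varepsilon s|V|/2$. By the Chernoff bound, there are fewer than $\varepsilon s|V|/4$ with probability at most $\exp(-\varepsilon s|V|/16)<2^{-|V|}$. A union bound proves (a).

A cycle of length $j$ in $H$ gives a cycle of length $2j$ in $Q$, so there is none with $j\le4$. ∎

Fix this graph $H$. We call the chosen edge in a block $B$ *the edge of $B$*.

### 4.3. The vectors

Let $\ell$ be an odd integer with $h^{1/6}\le\ell\le h^{1/6}+2$. At each vertex of $Q_0$ of degree $s$, choose uniformly random indices $i_1,\dots,i_\ell\in[h]$. For each edge $e$ of $Q_0$, choose a random sign $\zeta_e$ with mean $\sqrt\rho$. Make all these choices independently. If $e$ has label $v$, put
$$\omega_e=\zeta_e\,v_{i_1}\cdots v_{i_\ell},$$
using the indices at the end of $e$ of degree $s$.

Let $\mathcal E$ be the Euclidean space of real random variables on this finite probability space, with inner product $\langle f,f'\rangle=\mathbb E ff'$. For each point $y$ define the unit vector
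$$\varphi_y=\prod_{e\in y}\omega_e\in\mathcal E.$$
Since $\langle\varphi_y,\varphi_{y'}\rangle=\mathbb E\prod_{e\in y\triangle y'}\omega_e$, we have the following.

* **(V1)** $|\langle\varphi_y,\varphi_{y'}\rangle|\le\rho^{d(y,y')}$ for all points $y,y'$.
* **(V2)** If $y,y'$ are distinct points of a block, with labels $v,v'$, then $\langle\varphi_y,\varphi_{y'}\rangle=\rho\,(v\cdot v'/h)^\ell$.
* **(V3)** If the point $p$ lies on a path of $Q$ of length at most $2\Lambda$ from $y$ to $y'$, then
$$\langle\varphi_y,\varphi_{y'}\rangle=\langle\varphi_y,\varphi_p\rangle\langle\varphi_p,\varphi_{y'}\rangle.$$

For (V3), note that the two parts of the projected path use disjoint sets of vertices of degree $s$, so their products are independent.

For $g\in\mathcal E$ write $g(y)=\langle g,\varphi_y\rangle$, and define
$$\operatorname{Pos}(g)=\{y\in V:\ g(y)>2\tau,\text{ and }|g(p)|\le h\text{ whenever }d(p,y)\le1\}.$$
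If $g$ is standard Gaussian and $h$ is large, then every point $y$ satisfies
$$\mathbb P(y\in\operatorname{Pos}(g))\ge\tfrac12-\tau-2ks\,e^{-h^2/2}\ge\tfrac12-2\tau.\tag{8}$$

The next lemma shows that an edge inside $\operatorname{Pos}(g)$ is witnessed by one very large Gaussian coordinate.

**Lemma 6.** Let $K>0$, and let $h$ be large in terms of $K$ and $\tau$. For every block $B$ and every $p\in B$, there is a unit vector $u=u(B,p)$ such that:

1. $u$ is a linear combination of the $\varphi_y$ with $y\in B$, and the absolute values of its coefficients sum to at most $4\sqrt h$;
2. $\langle u,\varphi_p\rangle=0$;
3. for every $g\in\mathcal E$, if both ends of the edge of $B$ lie in $\operatorname{Pos}(g)$, then $\langle g,u\rangle\ge K$.

**Proof.** Let $cc'$ be the edge of $B$. All asymptotic notation is for $h\to\infty$, and is uniform in $Q$, $B$ and $p$. By (V2) and $\ell h^{-1/3}=o(1)$, we have $\sigma:=\langle\varphi_c,\varphi_{c'}\rangle=-1+o(1)$. We choose $r=1+o(1)$ and $\beta$ with $|\beta|\le h^{-2}$ so that
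$$\psi=\varphi_c+r\varphi_{c'}-\beta\varphi_p$$
is orthogonal to $\varphi_p$.

If $p=c$, take $r=-1/\sigma$ and $\beta=0$. If $p=c'$, take $r=-\sigma$ and $\beta=0$.

Otherwise, let $v,v',v''$ be the labels of $c,c',p$. Put $x=v\cdot v''/h$ and $x'=v'\cdot v''/h$, so that $|x+x'|\le2h^{-1/3}$. If $|x|\ge1/2$, take $r=(-x/x')^\ell=1+o(1)$ and $\beta=0$. If $|x|<1/2$, take $r=1$ and $\beta=\rho(x^\ell+x'^\ell)$, so that $|\beta|\le2(2/3)^\ell\le h^{-2}$. In both cases orthogonality follows from (V2), since $\ell$ is odd.

Now $|\psi|\le|\varphi_c+\varphi_{c'}|+|r-1|+|\beta|=o(1)$. By (V2), the Gram matrix of a block is $(1-\rho)\mathrm{Id}$ plus a positive semidefinite matrix. Since $\varphi_c$ has coefficient $1$ in $\psi$, it follows that $|\psi|\ge h^{-1/2}$. Thus $u=\psi/|\psi|$ satisfies parts 1 and 2.

If $c,c'\in\operatorname{Pos}(g)$, then $\langle g,\psi\rangle\ge2\tau-|\beta|h\ge\tau$. Hence $\langle g,u\rangle\ge\tau/|\psi|\ge K$. ∎

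## 5. The random set $\mathbf A$

### 5.1. Constants

We choose the constants in the following order. None of those in steps 1–4 depends on $\Lambda$ or $Q$.

1. Let $C$ and $\delta$ be as in Lemma 4, with $\alpha=\varepsilon/2$. Put $m_1=\lceil100\log(4/\varepsilon)\rceil$ and $\eta=\varepsilon/(4m_1)$. Let $T$ be the number that a standard normal variable exceeds with probability $\eta$.

2. Choose $h$ so that Lemma 5 and (8) hold, and so that Lemma 6 holds with $K=T+C+2$.

3. Choose $r_0$ with $\rho^{r_0}\le\delta^2/2$. Put $D=2\delta^{-2}(ks)^{r_0}$, and take $L=L(\delta,D)$ from Lemma 4. Set
$$a=10\sqrt L,\qquad m_2=\big\lceil10^4e^{a^2L^2}\log(4/\varepsilon)\big\rceil,\qquad b=\frac\varepsilon{8m_2}.$$

4. For an integer $R$, put $R_1=R^3\log(aL/b)$ and $N=Lk(ks)^{R_1}$. Since $\log N=O(R^3)$, we can choose $R$ so large that
$$2(ks)^Re^{-b^2R^2/4}\le b,\qquad4Ne^{-R^4/2}\le0.01,\qquad10R^2h^{3/2}\rho^R\le\tau.\tag{9}$$

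5. Choose $\Lambda\ge\max(r_0,R,R_1,2)$ large enough for Lemma 8 below, and construct $Q$, $H$ and the vectors $\varphi_y$.

The vectors $\varphi_y$ satisfy (6) with this $D$. To see this, let $|u|\le1$. Among the points with $|\langle u,\varphi_y\rangle|\ge\delta$, take a maximal collection $y_1,\dots,y_t$ at pairwise distances greater than $r_0$. For suitable signs, (V1) gives
$$t^2\delta^2\le\Big|\sum_i\pm\varphi_{y_i}\Big|^2\le t+t^2\delta^2/2.$$
So $t\le2\delta^{-2}$, and (6) follows from maximality and (Q1).

### 5.2. Dust and walls

A *dust* is a random subset of $V$ that contains each point independently with probability $\eta$.

Walls come from a second Gaussian field, which varies much more slowly. Let $\zeta'_e$, for $e\in E(Q_0)$, be independent random signs with mean $\exp(-1/(2R^3))$. The products $\chi_y=\prod_{e\in y}\zeta'_e$ are unit vectors in a Euclidean space $\mathcal E'$, and
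$$\langle\chi_y,\chi_{y'}\rangle=\exp(-d(y,y')/R^3).$$
For $\xi\in\mathcal E'$ write $\xi(y)=\langle\xi,\chi_y\rangle$. Define the *wall* of $\xi$ by
$$W(\xi)=\{y:\ |\xi(y)|\le b,\text{ or }|\xi(y)-\xi(y')|\ge b\text{ for some }y'\text{ with }d(y,y')\le R\}.$$
If $y\notin W(\xi)$, then $\xi$ has the same strict sign on the whole ball of radius $R$ around $y$.

For standard Gaussian $\xi$ and $d(y,y')\le R$, the variance of $\xi(y)-\xi(y')$ is at most $2/R^2$. By (Q1) and (9),
$$\mathbb P(y\in W(\xi))\le b+2(ks)^Re^{-b^2R^2/4}\le2b.\tag{10}$$

Now take a standard Gaussian $g\in\mathcal E$, dusts $Z_1,\dots,Z_{m_1}$, and standard Gaussians $\xi_1,\dots,\xi_{m_2}\in\mathcal E'$, all independent. Define
$$\mathbf A=\operatorname{Pos}(g)\setminus\Big(\bigcup_{i\le m_1}Z_i\ \cup\bigcup_{i\le m_2}W(\xi_i)\Big).\tag{11}$$
By (8) and (10), each point lies in $\mathbf A$ with probability at least
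$$\tfrac12-2\tau-m_1\eta-2m_2b\ge\tfrac12-\varepsilon.$$
This proves Proposition 3(b).

### 5.3. Prescribing one dust and one wall

It remains to prove (c). Fix a family $\mathcal S$ with $\mathbb P(\mathbf A\in\mathcal S)\ge\varepsilon$. Let $S\subseteq\mathcal E$ be the set of those $g$ for which (11) lies in $\mathcal S$ with probability at least $\varepsilon/2$ over the dusts and walls. Then $S$ is Borel and $\gamma(S)\ge\varepsilon/2$. Let $J$ be the set given by Lemma 4, and put
$$w=a\sum_{j\in J}\chi_j\in\mathcal E'.$$
Since $|w|\le aL$, the Gaussian change of measure formula and the Cauchy–Schwarz inequality give
$$\mathbb P(\xi\pm w\in E)\le\big(e^{a^2L^2}\,\mathbb P(\xi\in E)\big)^{1/2}\tag{12}$$
for standard Gaussian $\xi$ and every Borel set $E\subseteq\mathcal E'$.

Let $g\in\mathcal E$ and $Z,W\subseteq V$. Call the triple $(g,Z,W)$ *usable* if there are $g_*\in\mathcal E$ satisfying (7) and $A\in\mathcal S$ such that
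$$A\subseteq\operatorname{Pos}(g_*)\setminus(Z\cup W).$$
For fixed $Z$ and $W$ this is an open condition on $g$, so it is measurable.

**Lemma 7.** Let $g\in\mathcal E$ and $\xi\in\mathcal E'$ be standard Gaussians and let $Z$ be a dust, all independent. For either choice of sign, $(g,Z,W(\xi\pm w))$ is usable with probability at least $0.9$.

**Proof.** We use the following observation. Let $\nu$ be a probability measure on a finite set, and let $\mathcal T$ be a set of $m$-tuples with $\nu^m(\mathcal T)\ge\varepsilon/4$. Let $\mathcal U$ be the set of values that occur as an entry of some tuple in $\mathcal T$. Then $\mathcal T\subseteq\mathcal U^m$, so
$$\nu(\mathcal U)\ge(\varepsilon/4)^{1/m}\ge1-\frac{\log(4/\varepsilon)}m.\tag{13}$$

With probability at least $0.95$, there is $g_*\in S$ satisfying (7). Fix such $g$ and $g_*$, and consider (11) with $g_*$ in place of $g$.

Let $\mathcal T$ be the set of tuples $(Z_1,\dots,Z_{m_1})$ for which (11) lies in $\mathcal S$ with probability at least $\varepsilon/4$ over the walls. Since $g_*\in S$, the set $\mathcal T$ has probability at least $\varepsilon/4$. By (13), with probability at least $0.99$ the dust $Z$ is an entry of a tuple in $\mathcal T$. Fix such a $Z$ and such a tuple.

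The $m_2$-tuples of walls for which (11) now lies in $\mathcal S$ have total probability at least $\varepsilon/4$. By (13), $W(\xi)$ fails to be an entry of one of them with probability at most $10^{-4}e^{-a^2L^2}$. By (12), $W(\xi\pm w)$ fails with probability at most $0.01$.

If all three steps succeed, the resulting set (11) shows that the triple is usable. ∎

## 6. The coupling

We will construct two triples on one probability space, each with a distribution as in Lemma 7. We first need the vectors of Lemma 6 to be nearly orthonormal.

**Lemma 8.** Let $\Lambda$ be large in terms of $h$, $R$ and $N$, and let $\mathcal B$ be a set of at most $N$ blocks. For each $B\in\mathcal B$, we can choose an end $y_B$ of the edge of $B$, a vector $u_B$ of the form $u(B,p)$, and a vector $f_B\in\mathcal E$, so that:

1. the points $y_B$ are distinct;
2. the $f_B$ are orthonormal, and $|f_B-u_B|\le1/(20N)$;
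3. every point $y$ satisfies
$$\sum_{B\in\mathcal B:\ d(y,B)\ge R}|\langle f_B,\varphi_y\rangle|\le5h^{3/2}\rho^R.$$

**Proof.** Let $M$ be an integer that is large in terms of $h$, $R$ and $N$, and let $\Lambda\ge8NM$. Link two blocks of $\mathcal B$ if their distance is at most $2M$, and call the resulting components *clusters*.

For each cluster, choose a point of one of its blocks as a root. Every point within distance $M$ of the cluster is within distance $N(2M+1)+M\le\Lambda/2$ of the root. Hence all these points, and all blocks of the cluster, lie in the rooted tree given by (Q2).

Let $p_B$ be the parent of $B$ in the tree of its cluster, and put $u_B=u(B,p_B)$. Let $y_B$ be an end of the edge of $B$ other than $p_B$. Then $B$ is the parent of $y_B$. Blocks that share a point belong to the same cluster, so part 1 follows.

By Lemma 6 and (V1), every point $y$ satisfies
$$|\langle u_B,\varphi_y\rangle|\le4\sqrt h\,\rho^{d(y,B)}.\tag{14}$$
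Suppose that $y$ lies in the tree of the cluster of $B$ and is not a descendant of $B$. Then the path from $y$ to any point of $B$ passes through $p_B$. By (V3) and Lemma 6,
$$\langle u_B,\varphi_y\rangle=\langle u_B,\varphi_{p_B}\rangle\langle\varphi_{p_B},\varphi_y\rangle=0.\tag{15}$$

Let $B,B'$ be distinct blocks of one cluster. We may assume that $B'$ is not a descendant of $B$. Then no point of $B'$ is a descendant of $B$, so $\langle u_B,u_{B'}\rangle=0$ by (15). For blocks in different clusters, $|\langle u_B,u_{B'}\rangle|\le16h\rho^{2M}$. The Gram–Schmidt process therefore gives orthonormal vectors $f_B$ with $\max_B|f_B-u_B|\to0$ as $M\to\infty$, at a rate depending only on $h$ and $N$. This proves part 2.

Fix a point $y$. The blocks of $\mathcal B$ within distance $M$ of $y$ all belong to one cluster. By (15), among these only the ancestors of $y$ can have $\langle u_B,\varphi_y\rangle\ne0$. Distinct ancestor blocks lie at distinct distances from $y$. By (14), the sum in part 3 is at most
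$$4\sqrt h\sum_{j\ge R}\rho^j+4N\sqrt h\,\rho^M+N\max_B|f_B-u_B|.$$
The first term equals $4h^{3/2}\rho^R$, and the other two tend to $0$ as $M\to\infty$. ∎

### Proof of Proposition 3(c)

**Step 1: the walls.** Let $\xi\in\mathcal E'$ be standard Gaussian, and put $\xi^\pm=\xi\pm w$ and $W^\pm=W(\xi^\pm)$. Divide the points outside the two walls into an *inside* and an *outside*:
$$I=\{y\notin W^+\cup W^-:\ \xi^+(y)>0>\xi^-(y)\},\qquad O=V\setminus(I\cup W^+\cup W^-).$$

If $y\in I$, then $\xi^+(y)>b$ and $\xi^-(y)<-b$. Thus
$$b<w(y)=a\sum_{j\in J}\exp(-d(y,j)/R^3),$$
so $y$ is within distance $R_1$ of $J$. Let $\mathcal B$ be the set of blocks that meet $I$. By (Q1), $|\mathcal B|\le N$.

If $y\in I$, then $\xi^+>0>\xi^-$ on the whole ball of radius $R$ around $y$, so that ball is disjoint from $O$. Since blocks have diameter 1,
$$d(y,B)\ge R\qquad\text{for all }y\in O\text{ and }B\in\mathcal B.\tag{16}$$

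**Step 2: the Gaussian vectors and the dusts.** Condition on $\xi$, and take $y_B,u_B,f_B$ from Lemma 8, using a fixed choice for each possible $\mathcal B$. Let $g_0$ be a standard Gaussian vector in the orthogonal complement of the $f_B$. Let $x_B^+$ and $x_B^-$, for $B\in\mathcal B$, be standard normal variables. Take all of these independently, and put
$$g^+=g_0+\sum_{B\in\mathcal B}x_B^+f_B,\qquad g^-=-g_0+\sum_{B\in\mathcal B}x_B^-f_B.$$
Define sets $Z^+$ and $Z^-$ at the distinct points $y_B$ by
$$y_B\in Z^-\iff x_B^+>T,\qquad\quad y_B\in Z^+\iff x_B^->T.\tag{17}$$
Put every other point into each of $Z^+$ and $Z^-$ independently with probability $\eta$.

Given $\xi$, the vector $g^+$ is standard Gaussian and $Z^+$ is a dust. They are independent, because $g^+$ uses only $g_0$ and the $x_B^+$, whereas $Z^+$ uses only the $x_B^-$ and the additional coin tosses. Their joint conditional law does not depend on $\xi$. Hence $g^+$, $Z^+$ and $\xi$ are independent. In the same way, $g^-$, $Z^-$ and $\xi$ are independent.

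**Step 3: a good outcome.** Consider the following four events.

* **(E1)** Both $(g^+,Z^+,W^+)$ and $(g^-,Z^-,W^-)$ are usable. By Lemma 7, this fails with probability at most $0.2$.
* **(E2)** $|\xi(j)|<a$ for all $j\in J$. By Chebyshev's inequality, this fails with probability at most $L/a^2=0.01$.
* **(E3)** $|x_B^\pm|\le R^2$ for all $B\in\mathcal B$ and both signs. By (9), this fails with probability at most $0.01$.
* **(E4)** $|\langle g^\pm,u_B-f_B\rangle|\le1$ for all $B\in\mathcal B$ and both signs. By Chebyshev's inequality conditional on $\xi$, this fails with probability at most $2N/(20N)^2\le0.01$.

Fix an outcome in which all four hold. By (E1), there are vectors $g_*^\pm$, related to $g^\pm$ as in (7), and sets $A^\pm\in\mathcal S$ with
$$A^\pm\subseteq\operatorname{Pos}(g_*^\pm)\setminus(Z^\pm\cup W^\pm).$$
We show that $A^+$ and $A^-$ are compatible.

**Step 4: the intersection lies inside.** Every $j\in J$ has $w(j)\ge a$. By (E2), $\xi^+(j)>0>\xi^-(j)$, so $J\cap O=\emptyset$.

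Let $y\in O$. By (E3), (16), Lemma 8 and (9),
$$|g^+(y)+g^-(y)|\le2R^2\sum_{B\in\mathcal B}|\langle f_B,\varphi_y\rangle|\le10R^2h^{3/2}\rho^R\le\tau.$$
Since $y\notin J$, (7) gives $g_*^+(y)+g_*^-(y)<3\tau$. A point of $A^+\cap A^-$ would make this sum exceed $4\tau$. So $A^+\cap A^-$ avoids $O$. It also avoids both walls, and therefore
$$A^+\cap A^-\subseteq I.\tag{18}$$

**Step 5: the edges meeting the inside.** Let $B\in\mathcal B$, and suppose that both ends of its edge lie in $A^+$. Lemma 6 gives $\langle g_*^+,u_B\rangle\ge T+C+2$. By (7) and (E4),
$$x_B^+=\langle g^+,f_B\rangle\ge\langle g_*^+,u_B\rangle-C-1>T.$$
By (17), $y_B\in Z^-$, so $y_B\notin A^-$. The same argument applies with the signs exchanged. Thus, for every $B\in\mathcal B$,
$$\text{if the edge of $B$ lies in $A^+$ or lies in $A^-$, then }y_B\notin A^+\cap A^-.\tag{19}$$

Suppose that an edge of $H$ lies in $A^+\cap A^-$. Its block $B$ belongs to $\mathcal B$ by (18), and $y_B$ is one of its ends. This contradicts (19), so (C1) holds.

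Suppose that $c\,y\,c'$ is a path of $H$ with $c,c'\in A^+\cap A^-$ and $y\in A^+\cup A^-$. Its two edges are the edges of distinct blocks $B$ and $B'$, which belong to $\mathcal B$ by (18). Each of the two edges lies in $A^+$ or in $A^-$. By (19), $y_B\ne c$ and $y_{B'}\ne c'$. Hence $y_B=y=y_{B'}$, contradicting part 1 of Lemma 8. So (C2) holds.

Thus $A^+$ and $A^-$ are compatible members of $\mathcal S$. This proves Proposition 3, and with it Theorems 1 and 2. ∎
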